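\documentclass{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{rem}[theo]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LO}{\mathsf{LO}}
\newcommand{\LOCC}{\mathsf{LOCC}}
\newcommand{\ot}{\otimes}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\nb}[1]{\lVert #1\rVert_{\square}}
\newcommand{\nd}[1]{\lVert #1\rVert_{*}}
\newcommand{\nt}[2]{\lVert #1\rVert_{[#2]}}
\newcommand{\ip}[2]{\langle #1\vert #2\rangle}
\newcommand{\ket}[1]{\vert #1\rangle}

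\title{\bf A von Neumann multi-entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The entanglement entropy of a bipartite pure state is additive, asymptotically continuous and monotone under $\LOCC$, and in random tensor networks it is given by a minimal cut. Trace-invariants provide multipartite analogs of the R\'enyi entropies, but their von Neumann limit has been missing, because the continuation in the number of replicas is obstructed. We construct such a limit for any number $D$ of parties. The trace-invariant of the hypercube, which defines the R\'enyi-$2$ multi-entropy, is a power of a norm. Complex interpolation between this norm and its dual yields a one-parameter family of additive multi-entropies, and we prove that this family has a limit at the Euclidean norm. The resulting \emph{von Neumann multi-entropy} is fully additive, asymptotically continuous, and monotone under $\LOCC$ and under the merging of parties. It equals the regularization of the smoothed R\'enyi-$2$ multi-entropy. We then prove that, in every random tensor network, it is given by the minimal multiway cut. The cut is weighted by the von Neumann entropies of the links. For maximally entangled links and a unique minimal cut, the first correction is the multi-entropy of the bulk state. Finally, the multi-entropy bounds asymptotic conversion rates, with an exponential strong converse.
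\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The local unitary orbits of $D$-partite pure states are separated by \emph{trace-invariants}, a family of polynomials labeled by $D$-colored graphs. For $D=2$ these are the moments of a reduced density matrix, and their logarithms are R\'enyi entropies. Carrozza, Chevrier and Lionni have developed the multipartite side of this picture. They studied R\'enyi entropies labeled by graphs in \cite{CCL1}, and differences of such entropies, called \emph{entanglement spreads}, in \cite{CCL2}. As they point out in \cite{CCL1}, one element of the bipartite theory has no counterpart so far: the entanglement entropy itself.

This is a serious gap. The von Neumann entropy $S$ is what governs conversions between many copies of bipartite states, and what the Ryu--Takayanagi formula computes. It is additive and monotone under local operations and classical communication ($\LOCC$). Unlike the R\'enyi entropies, it is also \emph{asymptotically continuous}: for unit vectors $\psi,\phi\in\H$,
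\begin{equation}\label{eq:intro1}
|S(\psi)-S(\phi)| = O\big(\norm{\psi-\phi}\,\ln\dim\H\big)\,.
\end{equation}
Moreover, in a random tensor network state $\Psi$ \cite{HNQ,CLP}, one has at leading order
\begin{equation}\label{eq:intro2}
S(\Psi)\simeq\min_{\text{cuts}}\ \sum_{e\in\text{cut}} S(\text{link } e)\,.
\end{equation}

The best studied candidate for a multipartite version is the \emph{multi-entropy} of Gadde, Krishna and Sharma \cite{GKS}. It is a formal $n\to1$ limit of trace-invariants of degree $n^{D-1}$, and it was conjectured to obey \eqref{eq:intro2} with \emph{multiway} cuts, which separate all $D$ parties from one another. For $n=2$ and maximally entangled links, this formula was proven by Penington, Walter and Witteveen when $D=3$ \cite{PWW}, and by Hu, Lin and Nechita for all $D$ \cite{HLN}. For $n>2$, however, the replica symmetry is broken and the formula fails \cite{PWW,HLN}, which blocks the usual route to $n=1$. It was proposed in \cite{PWW} to smooth the $n=2$ quantity instead, with a gravitational argument that the result is the area of the minimal tripartition.

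The same gap appears in the theory of asymptotic conversions \cite{BPRST}. Vrana \cite{Vrana} showed that conversion rates between multipartite pure states, with sublinear quantum communication, are determined by the fully additive and asymptotically continuous $\LOCC$-monotones. His argument does not construct them. Smoothing and regularizing several known R\'enyi-type monotones returns only combinations of subsystem entropies \cite{Bugar}, and we know of no earlier explicit example of another kind.

The objective of this paper is to construct a von Neumann multi-entropy with all of the above properties. We keep the $n=2$ invariant fixed, and replace the continuation in $n$ by an interpolation of norms.

\paragraph{Main results and plan of the paper.} In {\bf Sec.~\ref{sec:gen}}, we recall that the hypercube invariant defines a norm, and we interpolate between this norm and its dual. This gives multiplicative norms $\nt{\cdot}{\theta}$, $-1\le\theta\le1$, with the Euclidean norm at $\theta=0$.

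In {\bf Sec.~\ref{sec:vN}}, we define multi-entropies $\M_\theta$ from these norms, and we prove that they have a limit $\M$ at $\theta=0$. Our first main result, Thm.~\ref{thm:main}, shows that $\M$ is additive, obeys \eqref{eq:intro1}, and is monotone under $\LOCC$ and under the merging of parties. It also identifies $\M$ with the regularized smoothed R\'enyi-$2$ multi-entropy, so that $\M$ does not depend on our choice of interpolation. The differences $\M_\theta-\M_{\theta'}$ are continuous analogs of entanglement spreads. They all vanish exactly when one of the spreads of \cite{CCL2} does (Cor.~\ref{cor:spread}).

In {\bf Sec.~\ref{sec:RTN}}, we prove that $\M$ is given by the minimal multiway cut in every random tensor network. For maximally entangled links the error is $O(1)$. If the minimal cut is unique, the $O(1)$ term is the multi-entropy of the bulk state (Thm.~\ref{thm:RTN}). For general links, the cut is weighted by von Neumann entropies, as in \eqref{eq:intro2} (Thm.~\ref{thm:links}). The new ingredient is an exact representation of a network state as an average over hypercubes of auxiliary networks.

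In {\bf Sec.~\ref{sec:rates}}, we show that $\M$ bounds asymptotic $\LOCC$ rates with an exponential strong converse (Thm.~\ref{thm:rates}). In particular, the minimal multiway cut bounds from below the number of Bell pairs needed to prepare a network state. The bound is attained at leading order for networks with one vertex.

\section{Generalities about the hypercube invariant}\label{sec:gen}

\subsection{Background and notations}

Throughout, $D\ge2$, and $\H=\H_1\ot\cdots\ot\H_D$ is finite-dimensional. We set $\ell=\frac12\ln\dim\H$. A \emph{state} is a vector of Euclidean norm $\norm{\psi}=1$, and $\rho_c$ is its reduced density matrix on $\H_c$. Inner products are antilinear in the first argument. Tensor products of $D$-partite vectors are taken party by party.

\paragraph{The hypercube.} Let $Q_D$ be the $D$-colored graph with vertex set $(\mathbb{Z}/2\mathbb{Z})^D$, in which $\omega$ is joined to $\omega+e_c$ by an edge of color $c$. Vertices of even weight are white and the others are black, so there are $k=2^{D-1}$ vertices of each kind. Given tensors $F_\omega\in\H$, place $F_\omega$ on each white vertex and $\overline{F_\omega}$ on each black vertex, and contract the $c$-th indices along the edges of color $c$. We denote the resulting number by $\T\big((F_\omega)_\omega\big)$, with the argument at $\omega=0$ written first. The trace-invariant of $Q_D$ is $\Tr_{Q_D}(F)=\T(F,\dots,F)$. We define
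\begin{equation}
\nb{F}=\Tr_{Q_D}(F)^{1/2k}\,,\qquad \M^{(2)}(\psi)=-4\ln\nb{\psi}\,.
\end{equation}
The second quantity is the R\'enyi-$2$ multi-entropy of \cite{GKS}. For $D=3$, $Q_3$ is the realignment moment $\mathrm{RM}_4$ of \cite{CCL2}. Removing the vertex $0$ defines a vector $\partial F\in\H$:
\begin{equation}
\ip{\partial F}{X}=\T(X,F,\dots,F)\qquad\text{for all }X\in\H\,.
\end{equation}
Finally, $\nd{W}=\max\{|\ip{W}{F}|:\nb{F}\le1\}$ is the dual norm.

\paragraph{Technical lemma.} The following facts rest on the reflection argument familiar from Gowers norms and graph norms \cite{Gowers,CL}. It was applied to trace-invariants in \cite{GJK}, where item~4 is the basis of a family of entanglement monotones. We include the proofs.

\begin{lem}\label{lem:box}
\begin{enumerate}
\item $\Tr_{Q_D}\ge0$, and $|\T((F_\omega)_\omega)|\le\prod_\omega\nb{F_\omega}$.
\item $\nb{\cdot}$ is a norm, multiplicative under tensor products. It does not increase under local contractions.
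\item $\nb{F}$ does not decrease when two parties are merged, and $e^{-\ell}\norm{F}\le\nb{F}\le\norm{F}$.
\item If the orthonormal vectors $\ket{j}_c$ belong to an additional register of party $c$, then $\nb{\sum_j\ket{j}_c\ot F_j}^2\le\sum_j\nb{F_j}^2$.
\item If $\nb{F}=1$, then $\partial F$ is the only vector $W$ with $\nd{W}\le1$ and $\ip{W}{F}=1$. Every $W$ with $\nd{W}=1$ is of this form, and $\nd{\cdot}$ is multiplicative.
\end{enumerate}
\end{lem}

\begin{proof}
1. Cutting the edges of color $c$ writes $\T$ as an inner product of two vectors, one for each half of the hypercube. The squared norm of either vector is the value of $\T$ on the family obtained by reflecting that half onto the other one. This shows that $\Tr_{Q_D}\ge0$. Applying the Cauchy--Schwarz inequality for $c=1,\dots,D$ in turn gives $|\T|^{2k}\le\prod_\omega\Tr_{Q_D}(F_\omega)$.

2. Expanding $\Tr_{Q_D}(F+F')$ and using item~1 gives the triangle inequality. Placing a product basis vector on all vertices but $0$ shows that $\nb{F}$ is at least the modulus of each coordinate of $F$. Hence $\nb{F}\ge e^{-\ell}\norm{F}$, and $\nb{\cdot}$ is a norm. Like any trace-invariant, $\Tr_{Q_D}$ is multiplicative and invariant under local isometries. After embedding its source and target in a common space, a local contraction is a convex combination of local unitaries.

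3. Contract the subcube $\omega_1=\omega_2=0$, and view the result as a matrix $X$ from its open legs of color $1$ to its open legs of color $2$. Then $\Tr_{Q_D}(F)=\Tr[(XX^\dagger)^2]$. If parties $1$ and $2$ are merged, we have $\Tr_{Q_{D-1}}(F)=\Tr[XX^\dagger]$. The claim follows from $\Tr[(XX^\dagger)^2]\le(\Tr XX^\dagger)^2$. Merging all parties gives $\nb{F}\le\norm{F}$.

4. The invariant of $\sum_j\ket{j}_c\ot F_j$ is a sum over assignments of an index $j$ to each of the $k$ edges of color $c$, with $F_j$ placed at both ends of that edge. By item~1, this sum is at most $(\sum_j\nb{F_j}^2)^k$.

5. The vector $\partial F$ has the two stated properties by item~1. The norm $\nb{\cdot}$ is differentiable away from $0$, being a root of a positive polynomial, so it has only one supporting functional at $F$. If $\nd{W}=1$, the maximum defining $\nd{W}$ is attained, so $W=\partial F$ for some $F$ with $\nb{F}=1$. Multiplicativity follows from $\partial F\ot\partial F'=\partial(F\ot F')$.
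\end{proof}

\subsection{Definition and properties of the interpolated norms}

\begin{defi}
A map $f$ from the strip $|\Re z|\le1$ to $\H$ is \emph{admissible} if it is bounded, continuous, and holomorphic in the interior. Its \emph{size} is
\[
[f]=\sup_{t\in\mathbb{R}}\ \max\big(\nb{f(1+it)}\,,\ \nd{f(-1+it)}\big)\,.
\]
For $|\theta|<1$ we set $\nt{F}{\theta}=\inf\{[f]: f\text{ admissible},\ f(\theta)=F\}$. We also set $\nt{\cdot}{1}=\nb{\cdot}$ and $\nt{\cdot}{-1}=\nd{\cdot}$.
\end{defi}

This is Calder\'on's complex interpolation method. By vertical translation, $\nt{f(z)}{\Re z}\le[f]$ on the whole strip. We will use one theorem about this method \cite[Thm.~4.5.1 and Cor.~4.5.2]{BL}: in finite dimension, the dual of an interpolated norm equals the corresponding interpolated norm of the two duals. Our endpoint norms are dual to each other and invariant under complex conjugation, so the theorem reads
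\begin{equation}\label{eq:duality}
\nt{F}{\theta}=\max\big\{|\ip{W}{F}| : \nt{W}{-\theta}\le1\big\}\,,\qquad -1\le\theta\le1\,.
\end{equation}

\begin{lem}\label{lem:three}
Let $-1\le a<b\le1$ and $\theta=(1-\lambda)a+\lambda b$ with $0<\lambda<1$. If $f$ is bounded and continuous for $a\le\Re z\le b$, and holomorphic in the interior, then
\[
\nt{f(\theta)}{\theta}\le\Big(\sup_t\nt{f(a+it)}{a}\Big)^{1-\lambda}\Big(\sup_t\nt{f(b+it)}{b}\Big)^{\lambda}\,.
\]
\end{lem}
\begin{proof}
Let $\nt{W}{-\theta}<1$, and choose an admissible $g$ with $g(-\theta)=W$ and $[g]<1$. The function $h(z)=\ip{g(-\bar z)}{f(z)}$ is holomorphic and bounded, and $|h(z)|\le\nt{f(z)}{\Re z}$ by \eqref{eq:duality}. Apply Hadamard's three-lines theorem to $h$, and take the supremum over $W$.
\end{proof}

In particular, let $L$ be a linear map between two $D$-partite spaces, of operator norm at most $C_+$ for $\nb{\cdot}$ and at most $C_-$ for $\nd{\cdot}$. Applying the lemma to $Lf$ gives
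\begin{equation}\label{eq:op}
\nt{LF}{\theta}\le C_+^{(1+\theta)/2}\,C_-^{(1-\theta)/2}\,\nt{F}{\theta}\,.
\end{equation}

\begin{prop}\label{prop:norms}
\begin{enumerate}
\item $\nt{F}{0}=\norm{F}$, and $\theta\mapsto\ln\nt{F}{\theta}$ is convex for $F\neq0$. For $0\le\theta\le1$,
\begin{equation}\label{eq:compare}
e^{-\theta\ell}\norm{F}\le\nt{F}{\theta}\le\norm{F}\le\nt{F}{-\theta}\le e^{\theta\ell}\norm{F}\,.
\end{equation}
\item Each $\nt{\cdot}{\theta}$ is multiplicative and invariant under local isometries.
\item For $0\le\theta\le1$ and $\widehat F=\sum_j\ket{j}_c\ot F_j$, one has $\nt{\widehat F}{-\theta}^2\ge\sum_j\nt{F_j}{-\theta}^2$.
\end{enumerate}
\end{prop}
\begin{proof}
1. By \eqref{eq:duality}, $\norm{F}^2\le\nt{F}{0}^2$. Both norms are self-dual, so dualizing gives the reverse inequality. (This is the classical fact that Hilbert space lies midway between a space and its dual, see \cite{Pisier}.) Convexity is Lem.~\ref{lem:three} for constant $f$. Lem.~\ref{lem:box} gives $\nb{F}\le\norm{F}$ and $\nd{F}\le e^\ell\norm{F}$. Convexity then gives the upper bounds on $\nt{F}{\pm\theta}$ in \eqref{eq:compare}, and duality gives the lower bounds.

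2. Both endpoint norms are multiplicative, so $[f\ot f']\le[f][f']$ and $\nt{F\ot F'}{\theta}\le\nt{F}{\theta}\nt{F'}{\theta}$. The same inequality at $-\theta$, together with \eqref{eq:duality}, gives the reverse one. A local isometry and its adjoint are contractions for $\nb{\cdot}$, hence for $\nd{\cdot}$, hence for $\nt{\cdot}{\theta}$ by \eqref{eq:op}.

3. We first claim that $\nt{\sum_j\ket{j}_c\ot W_j}{\theta}^2\le\sum_j\nt{W_j}{\theta}^2$. This is an equality at $\theta=0$, and it is Lem.~\ref{lem:box}(4) at $\theta=1$. In between, choose admissible $f_j$ with $f_j(\theta)=W_j$, and apply Lem.~\ref{lem:three} to $\sum_j\ket{j}_c\ot f_j$ with $a=0$ and $b=1$. The two suprema are at most $(\sum_j[f_j]^2)^{1/2}$, which proves the claim.

Now choose $W_j$ with $\nt{W_j}{\theta}=\nt{F_j}{-\theta}$ and $\ip{W_j}{F_j}=\nt{F_j}{-\theta}^2$. Pairing $\widehat F$ with $\sum_j\ket{j}_c\ot W_j$ gives
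\[
\sum_j\nt{F_j}{-\theta}^2\le\Big(\sum_j\nt{F_j}{-\theta}^2\Big)^{1/2}\nt{\widehat F}{-\theta}\,.\qedhere
\]
\end{proof}

\section{The von Neumann limit}\label{sec:vN}

\begin{defi}
For a state $\psi$ and $0<|\theta|\le1$, the \emph{multi-entropy of order} $\theta$ is
\begin{equation}
\M_\theta(\psi)=-\frac4\theta\ln\nt{\psi}{\theta}\,.
\end{equation}
\end{defi}

By Prop.~\ref{prop:norms}, $\M_\theta$ is additive, takes values in $[0,4\ell]$, and is non-increasing in $\theta$. At $\theta=1$ it equals $\M^{(2)}$.

\subsection{Preliminaries: bipartite setting}\label{sec:bip}

For $D=2$, a vector is a matrix and $\nb{\cdot}$ is its Schatten $4$-norm. By the standard interpolation of Schatten classes, $\nt{\cdot}{\theta}$ is the Schatten norm of exponent $4/(2-\theta)$. Hence $\M_\theta$ is the R\'enyi entanglement entropy of order $2/(2-\theta)$, and it tends to $S(\rho_1)$ as $\theta\to0$.

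This limit can be expressed without eigenvalues. The map $f(z)=\rho_1^{-z/4}\psi$ is admissible, with $f(0)=\psi$ and $[f]=1$, and
\[
S(\rho_1)=4\ip{\psi}{f'(0)}\,.
\]
We now show that the same formula holds for any $D$. The derivative $f'(0)$ is a classical object of interpolation theory \cite{RW,Kalton}. Here it plays the role of the entanglement Hamiltonian applied to $\psi$.

\subsection{Multipartite setting}

Call $f$ \emph{extremal} for a state $\psi$ if it is holomorphic on the open strip $|\Re z|<1$, with $f(0)=\psi$ and $\nt{f(z)}{\Re z}\le1$ throughout. Extremal maps exist. Indeed, since $\nt{\psi}{0}=1$, there are admissible maps $f_j$ with $f_j(0)=\psi$ and $[f_j]\to1$. They are uniformly bounded by \eqref{eq:compare}, and Montel's theorem provides a locally uniform limit of a subsequence.

\begin{prop}\label{prop:limit}
The limit $\M(\psi)=\lim_{\theta\to0}\M_\theta(\psi)$ exists. For any extremal $f$,
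\begin{equation}\label{eq:formula}
\M(\psi)=4\Re\ip{\psi}{f'(0)}\,.
\end{equation}
\end{prop}
\begin{proof}
Put $s=\Re\ip{\psi}{f'(0)}$, and let $\theta$ be small, of either sign. Since $\nt{f(-\theta)}{-\theta}\le1$,
\[
\nt{\psi}{\theta}\ge\Re\ip{f(-\theta)}{\psi}=1-\theta s+O(\theta^2)\,.
\]
For the upper bound, choose $u_\theta$ with $\nt{u_\theta}{-\theta}=1$ and $\ip{u_\theta}{\psi}=\nt{\psi}{\theta}$. By \eqref{eq:compare}, both $\norm{u_\theta}$ and $\ip{u_\theta}{\psi}$ tend to $1$, so $u_\theta\to\psi$. Writing $\psi=f(\theta)-\theta f'(0)+O(\theta^2)$, we get
\[
\nt{\psi}{\theta}=\Re\ip{u_\theta}{f(\theta)}-\theta\Re\ip{u_\theta}{f'(0)}+O(\theta^2)\le1-\theta s+o(\theta)\,.
\]
Thus $\ln\nt{\psi}{\theta}=-\theta s+o(\theta)$.
\end{proof}

We call $\M=\M_0$ the \emph{von Neumann multi-entropy}.

\begin{theo}\label{thm:main}
For any $D\ge2$, the function $\M$ is invariant under local isometries and under permutations of the parties, and it has the following properties.
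\begin{enumerate}
\item \emph{Additivity.} $\M(\psi\ot\phi)=\M(\psi)+\M(\phi)$ for all states $\psi,\phi$.
\item \emph{Asymptotic continuity.} For states $\psi,\phi\in\H$,
\[
|\M(\psi)-\M(\phi)|\le15\,(2+\ln\dim\H)\,\norm{\psi-\phi}\,.
\]
\item \emph{Monotonicity.} If a measurement by one party turns $\psi$ into $\psi_j$ with probability $p_j$, then $\sum_jp_j\M(\psi_j)\le\M(\psi)$.
\item \emph{Equipartition.} For every $\varepsilon\in(0,1)$,
\begin{equation}\label{eq:AEP}
\M(\psi)=\lim_{n\to\infty}\frac1n\max\big\{\M^{(2)}(\phi):\ \norm{\phi}=1,\ |\ip{\phi}{\psi^{\ot n}}|\ge\varepsilon\big\}\,.
\end{equation}
\item \emph{Coarse-graining.} $\M$ does not increase when two parties are merged. For $D=2$ it is the entanglement entropy.
\item \emph{Minimality.} $\M$ is the smallest additive and asymptotically continuous function of states that is bounded below by $\M^{(2)}$.
\end{enumerate}
\end{theo}

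In item 6, a function $E$ is called asymptotically continuous if $|E(\psi)-E(\phi)|\le\nu(\norm{\psi-\phi})(1+\ln\dim\H)$ for some non-decreasing function $\nu$ tending to $0$ at $0$.

\begin{proof}
The invariances and item 1 hold for each $\M_\theta$, and pass to the limit.

\medskip\noindent 2. Let $f$ and $g$ be extremal for $\psi$ and $\phi$. Put $\delta=\norm{\psi-\phi}\le2$ and $L=\max(1,\ell)$. By \eqref{eq:compare}, $\norm{f(z)}\le e^{\ell|z|}$. Cauchy's estimate on the disc $|z|<1/L$ gives $\norm{f'(0)}\le eL$, and likewise $\norm{g'(0)}\le eL$.

The function $h(z)=\ip{f(-\bar z)}{g(z)}$ is holomorphic on the unit disc, and $|h|\le1$ by \eqref{eq:duality}. The Schwarz--Pick lemma gives
\[
|h'(0)|\le1-|\ip{\psi}{\phi}|^2\le\delta^2\,,\qquad\text{where}\quad h'(0)=\ip{\psi}{g'(0)}-\ip{f'(0)}{\phi}\,.
\]
By \eqref{eq:formula},
\[
\tfrac14\big(\M(\phi)-\M(\psi)\big)=\Re\big[\ip{\phi-\psi}{g'(0)}+h'(0)+\ip{f'(0)}{\phi-\psi}\big]\,.
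\]
Hence $|\M(\phi)-\M(\psi)|\le8eL\delta+4\delta^2\le30L\delta$, which implies the claim.

\medskip\noindent 3. Suppose that party $c$ measures. The vector $\sum_j\sqrt{p_j}\,\ket{j}_c\ot\psi_j$ is the image of $\psi$ under a local isometry. By Prop.~\ref{prop:norms}, for $0<\theta\le1$,
\begin{equation}\label{eq:mono}
\sum_jp_j\nt{\psi_j}{-\theta}^2\le\nt{\psi}{-\theta}^2\,.
\end{equation}
Jensen's inequality gives $\sum_jp_j\M_{-\theta}(\psi_j)\le\M_{-\theta}(\psi)$, and we let $\theta\to0$.

\medskip\noindent 4. Let $\M^{(2)}_\varepsilon(\psi)$ be the maximum in \eqref{eq:AEP} for $n=1$, and put $\eta=\sqrt{1-\varepsilon^2}$. We claim that, for $0<\theta<1$,
\begin{equation}\label{eq:oneshot}
\M_\theta(\psi)-\frac4\theta\ln\frac1\eta+4\ln(1-\eta)\ \le\ \M^{(2)}_\varepsilon(\psi)\ \le\ \M_{-\theta}(\psi)+\frac4\theta\ln\frac1\varepsilon\,.
\end{equation}
Applying this to $\psi^{\ot n}$, dividing by $n$, and letting $n\to\infty$ and then $\theta\to0$, we obtain \eqref{eq:AEP} from Prop.~\ref{prop:limit}.

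For the upper bound in \eqref{eq:oneshot}, duality and convexity show that any competing state $\phi$ obeys
\[
\varepsilon\le\nt{\phi}{\theta}\nt{\psi}{-\theta}\le\nb{\phi}^\theta\,\nt{\psi}{-\theta}\,.
\]
For the lower bound, define $r>0$ by $\eta^{1-\theta}r^\theta=\nt{\psi}{\theta}$. For every $W\in\H$,
\[
|\ip{W}{\psi}|\le\nt{\psi}{\theta}\norm{W}^{1-\theta}\nd{W}^\theta=(\eta\norm{W})^{1-\theta}(r\nd{W})^\theta\le\eta\norm{W}+r\nd{W}\,.
\]
By the Hahn--Banach theorem, $\psi$ lies in the sum of the Euclidean ball of radius $\eta$ and the $\nb{\cdot}$-ball of radius $r$. So there is an $F$ with $\norm{\psi-F}\le\eta$ and $\nb{F}\le r$. The state $\phi=F/\norm{F}$ obeys $|\ip{\phi}{\psi}|\ge\varepsilon$ and $\nb{\phi}\le r/(1-\eta)$. Since $-4\ln r\ge\M_\theta(\psi)-\frac4\theta\ln\frac1\eta$, the claim follows.

\medskip\noindent 5. The first statement holds for $\M^{(2)}$ by Lem.~\ref{lem:box}(3), hence for $\M$ by \eqref{eq:AEP}. The second was shown in Sec.~\ref{sec:bip}.

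\medskip\noindent 6. We have $\M\ge\M_1=\M^{(2)}$. Let $E\ge\M^{(2)}$ be additive and asymptotically continuous. Let $\phi_n$ attain the maximum in \eqref{eq:AEP}, with its phase chosen so that $\norm{\phi_n-\psi^{\ot n}}^2\le2-2\varepsilon$. Then
\[
nE(\psi)\ge\M^{(2)}(\phi_n)-\nu\big(\sqrt{2-2\varepsilon}\big)(1+n\ln\dim\H)\,.
\]
Divide by $n$, and let $n\to\infty$ and then $\varepsilon\to1$.
\end{proof}

\begin{rem}
By item 5, $\M$ is at least the entanglement entropy of every bipartition, so it vanishes only on fully separable states. Monotonicity under coarse-graining was conjectured for the replica multi-entropy in \cite{GJKKS}.
\end{rem}

\subsection{Examples and entanglement spreads}

\begin{ex}\label{ex:GHZ}
Let $\psi=\sum_i\sqrt{p_i}\,\ket{i}^{\ot b}$ be shared by $b\ge2$ of the parties. Trivial parties do not affect $\nb{\cdot}$, so we may take $D=b$. On diagonal tensors, $\nb{\cdot}$ is the $\ell^{2^b}$ norm of the coefficients. Since $\partial$ preserves diagonal tensors, $\nd{\cdot}$ is the conjugate $\ell^q$ norm. The map
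\[
f(z)=\sum_ip_i^{\,1/2-z(1/2-2^{-b})}\,\ket{i}^{\ot b}
\]
therefore has size $1$, and \eqref{eq:formula} gives
\[
\M(\psi)=(2-2^{2-b})\,H(p)\,,
\]
with $H$ the Shannon entropy. By additivity, this determines $\M$ on all the spectral hypergraph-tensor states of \cite{CCL2}, which are tensor products of such states. For a Bell pair, $\nb{\psi}=2^{-1/4}$ and $\nd{\psi}=2^{1/4}$, so $\M_\theta=\ln2$ for all $\theta$.
\end{ex}

The vertex-contraction spread of \cite{CCL2}, for the graph $Q_D$, can be written as
\[
C^{[v]}_{Q_D}(\psi)=\ln\frac{\norm{\partial\psi}^2}{|\ip{\partial\psi}{\psi}|^2}\,.
\]
The next result shows that it detects flatness of the whole family $(\M_\theta)$.

\begin{cor}\label{cor:spread}
For $\theta<\theta'$, the difference $\M_\theta-\M_{\theta'}$ is non-negative and does not increase under local operations ($\LO$) between pure states. All these differences vanish on $\psi$ if and only if $C^{[v]}_{Q_D}(\psi)=0$.
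\end{cor}
\begin{proof}
If $\psi$ can be turned into $\phi$ by $\LO$, then $\psi$ equals $\phi\ot\chi$ up to local isometries, for some state $\chi$ \cite[Prop.~2.28]{CCL1}. So every non-negative additive invariant is an $\LO$-monotone.

All the differences vanish if and only if $\M_{-1}(\psi)=\M_1(\psi)$, that is, $\nb{\psi}\nd{\psi}=1$. Apply Lem.~\ref{lem:box}(5) to $F=\psi/\nb{\psi}$ and $W=\nb{\psi}\,\psi$. It shows that this happens if and only if $\partial\psi$ is proportional to $\psi$.
\end{proof}

For three parties, subtracting half of the subsystem entropies isolates a genuinely tripartite contribution \cite{PWW,IN}. At the R\'enyi-$2$ level this difference can be negative: for the state of Example~\ref{ex:GHZ} with $b=3$, it is $\frac32$ times the difference of the R\'enyi-$4$ and R\'enyi-$2$ entropies of $p$. In the von Neumann limit it has a sign.

\begin{prop}\label{prop:genuine}
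For $D=3$, the function $\M-\frac12\sum_cS(\rho_c)$ is non-negative and additive, hence an $\LO$-monotone. It vanishes on all spectral hypergraph-tensor states.
\end{prop}
\begin{proof}
Let $F\in\H$ have reduced matrices $\rho_c^F$. As a map from the $c$-th leg to the other two legs, $F$ has operator norm $\norm{\rho_c^F}_\infty^{1/2}$. So the vertex $0$ of $Q_3$ and its three neighbors contract to a vector of norm at most $\norm{F}\prod_c\norm{\rho_c^F}_\infty^{1/2}$. The same holds for the other four vertices. Hence
\[
\Tr_{Q_3}(F)\le\norm{F}^2\prod_c\norm{\rho_c^F}_\infty\,.
\]
Fix $\delta>0$ and take $F=(P_1\ot P_2\ot P_3)\psi^{\ot n}$, where $P_c$ projects on the eigenvalues of $\rho_c^{\ot n}$ below $e^{-n(S(\rho_c)-\delta)}$. By the law of large numbers, $\norm{F-\psi^{\ot n}}\to0$. Moreover $\rho_c^F\le P_c\,\rho_c^{\ot n}P_c$. Since $\M^{(2)}=-\frac12\ln\Tr_{Q_3}$, Eq.~\eqref{eq:AEP} gives $\M(\psi)\ge\frac12\sum_c(S(\rho_c)-\delta)$. The last statement follows from Example~\ref{ex:GHZ}.
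\end{proof}

\section{Multi-entropy of random tensor networks}\label{sec:RTN}

\subsection{Definition and minimal multiway cut formula}

A \emph{network} $\Gamma$ is a finite multigraph without loops. Its nodes are $D$ terminals $1,\dots,D$ and a set $V$ of bulk vertices. We assume that each bulk vertex is joined to some terminal by a path. Each edge $e$ carries the link state $N_e^{-1/2}\sum_{i=1}^{N_e}\ket{i}\ot\ket{i}$, with one factor at each end. The space $\H_c$ consists of the factors at terminal $c$.

Each $v\in V$ has an additional leg in a fixed space $\K_v$, possibly trivial, and we put $\K=\bigotimes_v\K_v$. At $v$ we place a tensor $g_v$ with independent standard complex Gaussian entries. Contracting all the $g_v$ with the links and with a vector $\varphi\in\K$ defines a random linear map $\Phi:\K\to\H$. Given a \emph{bulk state} $\varphi$, the network state is
\[
\Psi=\Phi\varphi/\norm{\Phi\varphi}\,.
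\]
Its law is unchanged if the $g_v$ are replaced by Haar-random unit vectors.

A \emph{multiway cut} is a partition of the nodes into regions $R_1,\dots,R_D$ with $c\in R_c$. Its weight is the sum of $\ln N_e$ over the edges that join different regions. Let $\tau$ be the minimal weight, and fix a cut of that weight. We regard $\K$ as a $D$-partite space, whose $c$-th factor is $\bigotimes_{v\in R_c\cap V}\K_v$. We write $N=\min_eN_e$. Constants below depend only on $\Gamma$ and on the spaces $\K_v$.

\begin{theo}\label{thm:RTN}
Let $\Gamma$ be any network, with any number $D$ of terminals, and let $\varphi$ be a bulk state.
\begin{enumerate}
\item For all bond dimensions and all $t>0$,
\[
\mathbb{P}\Big(\sup_{|\theta|\le1}|\M_\theta(\Psi)-\tau|>t\Big)\le C\Big(e^{-t/4}+\frac1N\Big)\,.
\]
\item Suppose that all bond dimensions equal $N$, and that the minimal multiway cut is unique. Then, for every $\theta\in[-1,1]$, including $\theta=0$,
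\begin{equation}\label{eq:FLM}
\M_\theta(\Psi)\underset{N\to\infty}{=}\tau+\M_\theta(\varphi)+o(1)\qquad\text{in probability.}
\end{equation}
\end{enumerate}
\end{theo}

For equal bond dimensions, $\M_\theta=O(\ln N)$, so item~1 gives $\E\,\M(\Psi)=\tau+O(1)$. It also shows that all the spreads of Cor.~\ref{cor:spread} have bounded expectation. Eq.~\eqref{eq:FLM} is a multipartite version of the quantum-corrected minimal surface formula \cite{FLM,HNQ}.

We prove the theorem by bounding the two endpoint norms. First, Wick's formula gives $\E\ip{\Phi\varphi'}{\Phi\varphi}=\ip{\varphi'}{\varphi}$ and
\begin{equation}\label{eq:var}
\E\big|\ip{\Phi\varphi'}{\Phi\varphi}-\ip{\varphi'}{\varphi}\big|^2\le\norm{\varphi}^2\norm{\varphi'}^2\sum_{\emptyset\ne U\subset V}\ \prod_{e\text{ leaving }U}\frac1{N_e}\ \le\ \frac{2^{|V|}}{N}\norm{\varphi}^2\norm{\varphi'}^2\,.
\end{equation}
Here $U$ is the set of vertices at which the two copies are exchanged. Next, define
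\[
Z(\varphi)=e^{k\tau/2}\,\E\Tr_{Q_D}(\Phi\varphi)\,.
\]
The following lemma is the R\'enyi-$2$ computation of \cite{PWW,HLN}, with a bulk state added.

\begin{lem}\label{lem:Z}
One has $Z(\varphi)\le(k!)^{|V|}\norm{\varphi}^{2k}$. Under the assumptions of Thm.~\ref{thm:RTN}(2), $Z(\varphi)=\nb{\varphi}^{2k}+O(1/N)$ for each fixed $\varphi\in\K$.
\end{lem}
\begin{proof}
By Wick's formula,
\[
\E\Tr_{Q_D}(\Phi\varphi)=\sum_{(\sigma_v)_{v\in V}}T_\sigma(\varphi)\prod_{e=xy}N_e^{-d(\sigma_x,\sigma_y)}\,.
\]
Each $\sigma_v$ is a bijection from the white to the black vertices of $Q_D$, and terminal $c$ carries the fixed bijection $\sigma_c(\omega)=\omega+e_c$. The number $d(\sigma,\sigma')$ is $k$ minus the number of cycles of $\sigma^{-1}\sigma'$. The factor $T_\sigma(\varphi)$ is the contraction of $k$ copies of $\varphi$ and of $\bar\varphi$ according to the $\sigma_v$, so $|T_\sigma(\varphi)|\le\norm{\varphi}^{2k}$.

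A non-trivial cycle has length at least two, so $d(\sigma,\sigma')\ge\frac12\#\{\omega:\sigma(\omega)\ne\sigma'(\omega)\}$. For each white vertex $\omega$, the labeling $x\mapsto\sigma_x(\omega)$ takes $D$ distinct values on the terminals. The edges along which it changes therefore contain a multiway cut, and have weight at least $\tau$. Summing over $\omega$, we see that every product over edges is at most $e^{-k\tau/2}$. This proves the first claim.

Equality requires the weight to be exactly $\tau$ for each $\omega$. Suppose that some nodes had labels other than those of the terminals. Some edge would join one of them to a node with a terminal's label, and giving that label to all of them would produce a cut of weight less than $\tau$. So each $\omega$ defines a minimal multiway cut. If this cut is unique, then $\sigma_v=\sigma_c$ for all $v\in R_c$. This configuration contributes $\Tr_{Q_D}(\varphi)\,e^{-k\tau/2}$, and every other one is smaller by a factor $O(1/N)$.
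\end{proof}

The main step is a matching bound on the dual norm.

\begin{lem}\label{lem:dual}
For every $\varphi\in\K$,
\[
\E\nb{\Phi\varphi}\le Z(\varphi)^{1/2k}\,e^{-\tau/4}\qquad\text{and}\qquad\E\nd{\Phi(\partial\varphi)}\le Z(\varphi)^{1-1/2k}\,e^{\tau/4}\,.
\]
\end{lem}
\begin{proof}
The first inequality is Jensen's. For the second, we build one copy $\Phi_\omega$ of the network for each vertex $\omega\ne0$ of $Q_D$. For each bulk vertex $v\in R_c$ and each edge $\{\omega,\omega+e_c\}$ of color $c$, take an independent Gaussian tensor, and use it at $v$ in both $\Phi_\omega$ and $\Phi_{\omega+e_c}$. For the edge $\{0,e_c\}$, take the original tensor $g_v$, which thus appears only in $\Phi_{e_c}$. Each $\Phi_\omega$ has the same law as $\Phi$.

Let $\E'$ be the expectation over all these tensors except the original ones. We claim that, for every $X\in\H$,
\begin{equation}\label{eq:key}
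\E'\,\T\big(X,(\Phi_\omega\varphi)_{\omega\ne0}\big)=e^{-k\tau/2}\,\ip{\Phi(\partial\varphi)}{X}\,.
\end{equation}
Each auxiliary tensor appears exactly twice, once conjugated. Averaging it joins the legs of $v\in R_c$ in the copy $\omega$ to the same legs in the copy $\omega+e_c$. By the definition of $\T$, the legs of terminal $c$ are joined in the same way. We examine the three kinds of objects that remain.
\begin{itemize}
\item Consider a link inside $R_c$. Its copies are contracted in pairs, each pair giving $1$. The exception is the copy at $e_c$, which stays in place.
\item Consider a link $e$ between $R_c$ and $R_{c'}$, with $c\neq c'$. Its copies are chained along the $k/2$ square faces of colors $(c,c')$. A face that avoids $0$ gives a closed loop of four links, of value $N_e^{-2}\cdot N_e=N_e^{-1}$. The face through $0$ gives a chain of three links, from the copy at $e_c$ to the copy at $e_{c'}$. This chain equals $N_e^{-1}$ times a single link. The total factor is $N_e^{-k/2}$.
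\item The copies of $\varphi$ are contracted according to $Q_D$ with the vertex $0$ removed, which gives $\overline{\partial\varphi}$.
\end{itemize}
What is left is the conjugate of the original network, applied to $\partial\varphi$ and contracted with $X$. The product of the factors $N_e^{-k/2}$ over the cut is $e^{-k\tau/2}$. This proves \eqref{eq:key}.

By \eqref{eq:key} and Lem.~\ref{lem:box}(1),
\[
\nd{\Phi(\partial\varphi)}\le e^{k\tau/2}\,\E'\prod_{\omega\ne0}\nb{\Phi_\omega\varphi}\,.
\]
We now take the full expectation, and apply H\"older's inequality to the $2k-1$ factors. This gives the bound $e^{k\tau/2}\big(Z(\varphi)e^{-k\tau/2}\big)^{1-1/2k}$, as required.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:RTN}]
1. By Lem.~\ref{lem:box}(5), we can write $\varphi=\nd{\varphi}\,\partial\varphi'$ with $\nb{\varphi'}=1$. Lems.~\ref{lem:Z} and \ref{lem:dual} then give
\begin{equation}\label{eq:endpoints}
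\E\nb{\Phi\varphi}\le Ce^{-\tau/4}\,,\qquad\E\nd{\Phi\varphi}\le Ce^{\tau/4}\,.
\end{equation}
By \eqref{eq:var}, $\norm{\Phi\varphi}^2\ge1/2$ except with probability $O(1/N)$. Markov's inequality now bounds the probability that $\M_1(\Psi)<\tau-t$ or $\M_{-1}(\Psi)>\tau+t$. We conclude because $\M_1\le\M_\theta\le\M_{-1}$.

\medskip\noindent 2. All limits in this part are in probability. Fix $\chi\in\K$ with $\nb{\chi}=1$, and put
\[
X=e^{\tau/4}\nb{\Phi\chi}\,,\qquad Y=e^{-\tau/4}\nd{\Phi(\partial\chi)}\,.
\]
By the two lemmas, $\E(X+Y)\le2+o(1)$. By \eqref{eq:var}, $XY\ge|\ip{\Phi(\partial\chi)}{\Phi\chi}|\to1$, so $X+Y\ge2-o(1)$. Together, these facts force $X+Y\to2$. Then $(\sqrt X-\sqrt Y)^2=X+Y-2\sqrt{XY}\to0$, so $X\to1$ and $Y\to1$.

Fix $\delta>0$. For each endpoint norm on the fixed space $\K$, choose finitely many unit vectors whose convex hull contains the ball of radius $(1+\delta)^{-1}$. Recall that every unit vector of $\nd{\cdot}$ is of the form $\partial\chi$. It follows that the operator norm of $\Phi$ is at most $(1+o(1))e^{-\tau/4}$ for $\nb{\cdot}$, and at most $(1+o(1))e^{\tau/4}$ for $\nd{\cdot}$. By \eqref{eq:op},
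\[
\nt{\Phi W}{\theta}\le(1+o(1))\,e^{-\theta\tau/4}\,\nt{W}{\theta}\qquad\text{for all }W\in\K,\ |\theta|\le1\,.
\]
To get a lower bound, choose $W$ with $\nt{W}{-\theta}=1$ and $\ip{W}{\varphi}=\nt{\varphi}{\theta}$. Then
\[
\nt{\Phi\varphi}{\theta}\ge\frac{|\ip{\Phi W}{\Phi\varphi}|}{\nt{\Phi W}{-\theta}}\ge(1-o(1))\,e^{-\theta\tau/4}\,\nt{\varphi}{\theta}\,.
\]
Since $\norm{\Phi\varphi}\to1$, this proves \eqref{eq:FLM} for $\theta\ne0$. The case $\theta=0$ follows from $\M_\theta\le\M\le\M_{-\theta}$ for $\theta>0$, and from the continuity of $\M_\theta(\varphi)$ at $\theta=0$.
\end{proof}

\begin{ex}\label{ex:Haar}
The Haar-random state on $(\mathbb{C}^N)^{\ot D}$ is a network with one vertex, so its multi-entropy is $(D-1)\ln N+O(1)$. For $D=3$, the only linear combination of subsystem entropies that agrees with $\M$ on Bell pairs is $\frac12\sum_cS(\rho_c)$, which is at most $\frac32\ln N$. So $\M$ is not such a combination.
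\end{ex}

\subsection{Links with arbitrary entanglement spectra}

We now let each edge carry $n$ copies of a fixed entangled bipartite state, with entanglement entropy $s_e>0$. We take the spaces $\K_v$ to be trivial. Let $\tau_s$ be the minimal weight of a multiway cut for the weights $s_e$. The R\'enyi-$2$ multi-entropy is not given by $n\tau_s$ in general, as a single edge already shows. The von Neumann multi-entropy is.

\begin{theo}\label{thm:links}
With probability tending to $1$ as $n\to\infty$, the network state $\Psi_n$ obeys
\[
\M(\Psi_n)=n\,\tau_s+O\big(\sqrt{n\ln n}\big)\,.
\]
\end{theo}
\begin{proof}
Let $\delta=C\sqrt{n\ln n}$. In each link, keep only the Schmidt weights $\lambda$ with $|\ln\lambda+ns_e|\le\delta$. By Hoeffding's inequality, the discarded weight is at most $n^{-4}$ if $C$ is large enough. The number $N_e$ of remaining weights satisfies $\frac12e^{ns_e-\delta}\le N_e\le e^{ns_e+\delta}$.

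Let $\Phi$ and $\Phi'$ be the unnormalized network vectors with the full and the truncated links. Wick's formula gives $\E\norm{\Phi-\Phi'}^2=O(n^{-4})$. Eq.~\eqref{eq:var} holds for $\Phi$ with $1/N_e$ replaced by the purity of the link, which tends to $0$, so $\norm{\Phi}\to1$ in probability. Hence $\Psi'=\Phi'/\norm{\Phi'}$ is within $O(1/n)$ of $\Psi_n$, with probability tending to $1$. Since $\ln\dim\H=O(n)$, Thm.~\ref{thm:main}(2) gives $\M(\Psi_n)=\M(\Psi')+O(1)$.

Each truncated link is obtained from the maximally entangled link of dimension $N_e$ by applying a diagonal matrix, with entries $\sqrt{N_e\lambda}\le e^\delta$. This matrix is $e^\delta$ times a convex combination of diagonal unitaries. A unitary on a link can be absorbed into an adjacent Gaussian tensor without changing its law, or into a terminal without changing our norms. By the triangle inequality, \eqref{eq:endpoints} therefore holds for $\Phi'$ up to a factor $e^{O(\delta)}$. The minimal cut for the dimensions $N_e$ has weight $n\tau_s+O(\delta)$. By Markov's inequality, with probability tending to $1$,
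\[
n\tau_s-O(\delta)\le\M_1(\Psi')\le\M(\Psi')\le\M_{-1}(\Psi')\le n\tau_s+O(\delta)\,.\qedhere
\]
\end{proof}

\section{Application to asymptotic conversions}\label{sec:rates}

\begin{theo}\label{thm:rates}
Suppose that an $\LOCC$ protocol turns $\psi^{\ot n}$ into a density matrix $\sigma$. Then, for every state $\chi$ such that $\sigma$ acts on the space of $\chi^{\ot m}$, and every $0<\theta\le1$,
\[
\langle\chi^{\ot m}|\sigma|\chi^{\ot m}\rangle\le\exp\Big(-\frac\theta2\big(m\,\M_\theta(\chi)-n\,\M_{-\theta}(\psi)\big)\Big)\,.
\]
In particular, if $m/n\to r$ with $r\,\M(\chi)>\M(\psi)$, the fidelity tends to $0$ exponentially fast.
\end{theo}
\begin{proof}
Refine the protocol so that each outcome has one Kraus operator, and so that each discarded system is measured in a basis. Then $\sigma$ is a mixture of pure states $\phi_j$ with probabilities $p_j$. Applying \eqref{eq:mono} at each step gives $\sum_jp_j\nt{\phi_j}{-\theta}^2\le\nt{\psi}{-\theta}^{2n}$. By \eqref{eq:duality},
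\[
\sum_jp_j|\ip{\chi^{\ot m}}{\phi_j}|^2\le\nt{\chi}{\theta}^{2m}\,\nt{\psi}{-\theta}^{2n}\,,
\]
which is the stated bound. For the last claim, Prop.~\ref{prop:limit} provides a $\theta>0$ with $r\,\M_\theta(\chi)>\M_{-\theta}(\psi)$.
\end{proof}

Define the \emph{entanglement cost} $E_C(\chi)$ as $\ln2$ times the least asymptotic number of Bell pairs per copy from which $\chi^{\ot m}$ can be prepared by $\LOCC$, with fidelity tending to $1$. The Bell pairs may be distributed among the pairs of parties in any way.

\begin{cor}
For every state $\chi$,
\[
\M(\chi)\le E_C(\chi)\le\sum_cS(\rho_c)-\max_cS(\rho_c)\,.
\]
Thus the cost of a random tensor network state is at least its minimal multiway cut, up to the errors in Thms.~\ref{thm:RTN} and \ref{thm:links}. Equality holds, up to the same errors, when the network has one bulk vertex, joined to each terminal by one edge.
\end{cor}
\begin{proof}
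Each Bell pair contributes $\ln2$ to $\M_{-\theta}$, so the lower bound follows from Thm.~\ref{thm:rates}. For the upper bound, one party prepares $\chi^{\ot m}$, compresses the shares of the others, and teleports them.

For one bulk vertex, the minimal multiway cut consists of all edges except a heaviest one. Moreover, $S(\rho_c)$ is at most the weight of the $c$-th edge, up to the stated errors. This is a dimension bound for maximally entangled links. For general links, it follows from the bipartite case of Thm.~\ref{thm:links}.
\end{proof}

For example, a tripartite Haar-random state of local dimension $N$ costs $2\ln N-O(1)$, while subsystem entropies only give the lower bound $\frac32\ln N$. In this example the bound at $\theta=1$ suffices, and that bound is close to the monotones of \cite{GJK}. For links that are not maximally entangled, the limit $\theta\to0$ is what gives the exact leading term.

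\section{Outlook}

The function $\M$ is not the analytic continuation in the replica number proposed in \cite{GKS}. On a GHZ state of dimension $N$, that continuation gives $(D-1)\ln N$, whereas $\M=(2-2^{2-D})\ln N$. What singles out $\M$ is Thm.~\ref{thm:main}: it is related to the R\'enyi-$2$ multi-entropy exactly as the von Neumann entropy is related to the R\'enyi-$2$ entropy.

Several questions remain open. Formula \eqref{eq:formula} involves a single copy of the state, but it requires solving an extremal problem, and we do not have a closed form for general states. We also do not know for which networks with several vertices the minimal multiway cut is the exact entanglement cost. Finally, Secs.~\ref{sec:gen} and \ref{sec:vN} rely mainly on the H\"older inequality of Lem.~\ref{lem:box}(1). Similar inequalities hold for other graphs with enough reflections \cite{CL,GJK}, and it would be interesting to know which features of a network the corresponding von Neumann limits measure.

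\end{document}
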